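\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\one}{\mathbf 1}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\calb}{\mathcal B}
\newcommand{\cale}{\mathcal E}
\newcommand{\calw}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vis}{vis}
\DeclareMathOperator{\st}{st}

\title{An approximate version of K\"onig's theorem for $3$-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By K\"onig's theorem, a regular bipartite graph has a perfect matching.
We prove that a $D$-regular linear $3$-graph on $n$ vertices has a matching
missing at most $n(\log D)^{O(1)}/D$ vertices. This is best possible up to the
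logarithmic factor, and it replaces the exponent $1/2$ in the bound of Alon, Kim
and Spencer \cite{aks} by $1$. The proof, which applies to every fractional
matching with small weight on each pair of vertices, enlarges a matching along
random alternating walks.
\end{abstract}

\maketitle

\section{Matchings and fractional matchings in $3$-graphs}

A {\em $k$-graph} is a finite hypergraph $H=(V,E)$ whose edges have $k$ vertices.
It is {\em linear} if no two edges share two vertices. As usual, $\nu(H)$ and
$\tau(H)$ are its matching and covering numbers. For $x:E\to[0,\infty)$ we write
$|x|$ for the total weight, $x(v)$ for the weight of the edges containing $v$, and
$x(uv)$ for the weight of those containing both $u$ and $v$. If $x(v)\le1$ for all
$v$ then $x$ is a {\em fractional matching}, and it is {\em perfect} if equality
always holds. We call $x$ {\em $\alpha$-diffuse} if $x(uv)\le\alpha$ for all $u\ne v$.

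In a bipartite graph K\"onig's theorem gives $\nu=\tau\ge|x|$. The extensions to
hypergraphs that come from the theorem of Aharoni and Haxell \cite{ah} either
change the notion of a cover, as in the tree version of Aharoni, Berger and Ziv
\cite{abz}, or lose a constant factor, as in Aharoni's inequality $\tau\le2\nu$
for tripartite $3$-graphs \cite{ryser}. For diffuse fractional matchings the loss
disappears in the limit: by the theorem of Frankl, R\"odl and Pippenger (see
\cite{fr} and \cite{kahn}), $\nu\ge(1-o(1))|x|$ as $\alpha\to0$. On the rate of
convergence, the basic result is that of Alon, Kim and Spencer \cite{aks}:

\begin{theorem}
\label{aks}
A $D$-regular linear $3$-graph on $n$ vertices has a matching missing
$O(nD^{-1/2}\log^{3/2}D)$ vertices.
\end{theorem}

For $k$-graphs they obtained the exponent $1/(k-1)$, and they asked whether it is
the right one. Non-linear versions were given in \cite{kr} and \cite{vu}. In
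\cite{kkmo} the exponent was raised by $\Theta(k^{-3})$ for $k>3$. For $k=3$, as far
as we know, the exponent $1/2$ has been improved only for special, dense
hypergraphs, notably Latin squares and Steiner triple systems (see \cite{hs},
\cite{kpsy} and \cite{montgomery}). We shall prove that the right exponent for
$3$-graphs is $1$. This is a special case of the following:

\begin{theorem}
\label{main}
There is a constant $C$ such that, if $0<\alpha\le1$ and $x$ is an
$\alpha$-diffuse fractional matching in a $3$-graph $H$, then
$$\nu(H)\ge\bigl(1-C\alpha\log^C(3/\alpha)\bigr)|x|.$$
\end{theorem}

Taking $x\equiv1/D$ gives:

\begin{corollary}
\label{linear}
For $D\ge2$, a $D$-regular linear $3$-graph on $n$ vertices has a matching missing
$O(nD^{-1}\log^CD)$ vertices.
\end{corollary}

Both statements are sharp apart from the logarithms. For even $D$ the addition
table of $\mathbb Z_D$ has no transversal. It is a $D$-regular linear $3$-graph on
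$3D$ vertices, and in a disjoint union of copies of it every matching misses at
least $n/D$ vertices.

It is enough to treat perfect fractional matchings:

\begin{theorem}
\label{perfect}
If $\alpha$ is small enough, a $3$-graph on $n$ vertices with an $\alpha$-diffuse
perfect fractional matching has a matching missing at most
$\alpha n\log^{O(1)}(1/\alpha)$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{perfect}]
We may assume that $\alpha$ is small, $x$ is rational, and all $x(v)$ are positive.
Let $k_v=\lfloor1/x(v)\rfloor$. Take copies of $H$ indexed by
$\prod_v\{1,\ldots,k_v\}$, and identify copies of a vertex $v$ whose indices differ
only in the coordinate $v$. Two copies of $H$ share at most one vertex, so $x$
remains $\alpha$-diffuse, and the ratio $\nu/|x|$ does not increase. Thus we may
assume that $x(v)\ge1/2$ for all $v$. Then $k=\sum_v(1-x(v))\le3|x|$.

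Passing to disjoint copies, assume that $k$ is zero or an integer larger than
$1/\alpha$. Add two sets $U,U'$ of $k$ new vertices, and give each triple
$\{v,u,u'\}$ $(v\in V,\ u\in U,\ u'\in U')$ the weight $(1-x(v))/k^2$. We obtain an
$\alpha$-diffuse perfect fractional matching on $3(|x|+k)\le12|x|$ vertices. A
matching contains at most $k$ new triples, and the theorem follows.
\end{proof}

Here is the idea of the proof of Theorem \ref{perfect}. Call the vertices missed by a matching $M$ {\em holes}, and let $p$
be their density. The nibble method behind Theorem \ref{aks} stops near
$p=\sqrt\alpha$, when a typical hole no longer lies in an edge of holes. But as long
as $p\gg\alpha$, a typical vertex lies in many edges containing {\em one} hole. Such
an edge links two edges of $M$, and a set of disjoint links that outnumber the edges
of $M$ they meet enlarges $M$. We find such sets by joining random walks. The
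exchange moves about $\log(1/\alpha)$ holes for each one it removes, and most of the
work is in keeping the holes evenly distributed.

Several ingredients have precedents. Augmentation after a nibble is used in
\cite{kkmo} and \cite{kpsy}, in the latter along alternating paths in unused colours.
Exchanges given by subgraphs with more edges than vertices occur in local search
for set packing (see \cite{cygan}). Lemma \ref{round} is a martingale form of the
nibble, and Lemma \ref{net} iterates Maurey's sampling argument \cite{pisier}.

\section{Rounding a fractional matching}

Inequalities between vectors or matrices are meant entry by entry, and $\preceq$ is
the semidefinite order. For a matrix, $\|\cdot\|$ is the operator norm,
$\|\cdot\|_F$ the Frobenius norm, and $\|\cdot\|_1$ the sum of the absolute values of
the entries. We write $\one_M$ for the indicator of $M$, and $\one$ for the all-one
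vector.

We use two known inequalities. The first is Freedman's \cite{freedman}: if
$|Y_i|\le b$, $\EE[Y_i\mid\text{past}]\le0$ and
$\sum\EE[Y_i^2\mid\text{past}]\le\sigma^2$, then the partial sums of the $Y_i$ reach
$h>0$ with probability at most $\exp(-h^2/(2\sigma^2+2bh))$. The second is a
consequence of Lieb's theorem \cite[Corollary 3.3]{tropp}: for a fixed symmetric
matrix $Y$ and a random symmetric matrix $X$ we have
$\EE\tr e^{Y+X}\le\tr\exp(Y+\log\EE e^X)$. If $\EE X=0$ and $\|X\|\le1$ then
$\log \EE e^X\preceq\EE e^X-I\preceq\EE X^2$, and so
\begin{equation}
\label{lieb}
\EE\tr\exp(Y+X)\le\tr\exp(Y+\EE X^2).
\end{equation}
We also use the convexity of the square, in the form
\begin{equation}
\label{square}
\Bigl(\sum c_iX_i\Bigr)^2\preceq\|c\|_1\sum|c_i|X_i^2 .
\end{equation}

\begin{definition}
A random vector $Z$ is {\em $B$-controlled}, with {\em centre} $\Delta$ and
{\em activity} $a\ge0$, if
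$$\EE\tr\exp\Bigl(Y+\sum_i(Z_i-\Delta_i)X_i\Bigr)\le
\tr\exp\Bigl(Y+B\sum_ia_iX_i^2\Bigr)$$
for all symmetric matrices $Y,X_i$ of the same order with $\|X_i\|\le1/B$.
\end{definition}

If $\|w\|_\infty\le9$ and $0<\eps\le1$, the scalars $X_i=\pm\eps w_i/(9B)$ give
\begin{equation}
\label{tail}
\Pr\bigl(|\ip{Z-\Delta}{w}|>\eps\ip{a}{|w|}+h\bigr)\le2e^{-\eps h/(9B)},
\end{equation}
where $|w|$ is here the vector of absolute values.

\begin{lemma}
\label{round}
Let $\lambda$ be a $\beta$-diffuse weighting of a finite family of non-empty sets of
size at most $s$, repetitions allowed. Suppose that $\lambda(v)\le1-\eta$ for all
$v$, where $0<\eta\le1/2$, and that $\sum_{v\in e}\lambda(v)\le3$ for each set $e$.
Then there are a random matching $J$ and a random vector $F\ge0$ such that
$\one_J+F$ is $B_0$-controlled with centre and activity $\lambda$, and
$$\EE\|F\|_1\le B_0|\lambda|e^{-1/(B_0\beta)}.$$
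Here $B_0=(s/\eta)^c$ for an absolute constant $c$.
\end{lemma}

\begin{proof}
Let $c_v=\lambda(v)+\eta/(2s)$, and let $k$ be a very large integer. Start with
weights $w=\lambda$, and with $J=\emptyset$, $F=0$. Step $i$ $(0\le i<k)$ has two
parts. First, call $v$ {\em full} if $w(v)(1-c_vi/k)>c_v$. For each set $e$ containing
a full vertex, add $(1-i/k)w_e$ to $F_e$ and put $w_e=0$. Second, select at most one
set, choosing $e$ with probability $w_e/k$, and add it to $J$. Let $\pi_e$ be the
probability that the selected set meets $e$. If it does, put $w_e=0$, and otherwise
divide $w_e$ by $1-\pi_e$.

Clearly $J$ is a matching, and $(1-i/k)w+\one_J+F$ is a martingale leading from
$\lambda$ to $\one_J+F$. In the second part of a step no vertex is full, so
$w(v)\le2/\eta$, and by convexity
$$\sum_i\pi_e\le\sum_{v\in e}\int_0^1\frac{c_v\,dt}{1-c_vt}
=\sum_{v\in e}\log\frac1{1-c_v}\le\frac{3+\eta/2}{1-\eta/2}\log\frac2\eta .$$
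Hence $w\le(2/\eta)^5\lambda$ throughout. It follows that the increments $d$ of the
martingale satisfy $\|d\|_1\le b$ and
$\EE[|d_e|\mid\text{past}]\le b\lambda_e/k$, with $b=(s/\eta)^{O(1)}$. By
(\ref{square}), the conditional expectations of the matrices $(\sum d_eX_e)^2$ add
up to at most $b^2\sum\lambda_eX_e^2$. Applying (\ref{lieb}) to the steps, from the
last to the first, shows that $\one_J+F$ is $b^2$-controlled.

Fix $v$. Let $Y_i$ be the change of $w(v)(1-c_vi/k)$ caused by the second part of
step $i$ and the passage to $i+1$, except that $Y_i=0$ if the selected set contains
$v$ (in which case $v$ is never full afterwards). Then
$$\EE[Y_i\mid\text{past}]=\frac{w(v)}k\bigl(w(v)(1-c_vi/k)-c_v\bigr)\le0 .$$
Also $|Y_i|\le2s(2/\eta)^5\beta$, since $\lambda$ is $\beta$-diffuse, and
$\sum_i\EE[|Y_i|\mid\text{past}]\le(s/\eta)^{O(1)}$. For $v$ to become full, a partial
sum must reach $\eta/(2s)$. By Freedman's inequality this has probability at most
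$e^{-1/(B_0\beta)}$. When it happens, $v$ contributes at most $(2/\eta)^5\lambda(v)$ to
$\|F\|_1$. Summing over $v$ finishes the proof.
\end{proof}

\section{Balanced systems of holes}

From now until the end of Section \ref{sec:proof}, $x$ is an $\alpha$-diffuse perfect
fractional matching of $H=(V,E)$, and $\alpha$ is small. Passing to disjoint copies,
we assume that $n=|V|$ is divisible by $3$ and that $n\ge\alpha^{-2}$. Put
$L=\lceil\log(1/\alpha)\rceil$ and
$$\delta=L^{-c_1},\quad T=10L^2/\delta,\quad K=L(T+1),\quad\theta=K^{-3},\quad
\eps=\theta\delta/L,$$
$$B=L^{c_2},\qquad G_j=K^jL^{c_3}\alpha n\quad(j=0,1,2,3).$$
The integers $c_1,c_2,c_3$ are large constants, chosen in this order. The constants
in $O(\cdot)$ do not depend on them. The $G_j$ are the additive errors we can afford.
In all the lemmas below it is assumed that
\begin{equation}
\label{range}
\alpha L^{c_3}\le p\le L^{-2}.
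\end{equation}

Let $A$ be the vertex-edge incidence matrix, so that $Ax=\one$. For $\xi\in\R^V$
define a symmetric matrix by
$$S_\xi(u,v)=\tfrac12\sum_{c:\ uvc\in E}x_{uvc}\,\xi_c ,$$
and let $N=S_{\one}$. Then $N$ is doubly stochastic, its entries are at most
$\alpha/2$, and $S_\xi\one=N\xi$. For $\psi\in\R^V$ write
$\psi(f)=\sum_{v\in f}\psi_v$ and $\cale(\psi)=\sum_fx_f|\psi(f)|$. Since
$(\psi+2N\psi)_v=\sum_{f\ni v}x_f\psi(f)$, we have
\begin{equation}
\label{energy}
\cale(\psi)\le\|\psi\|_1,\qquad\|\psi+2N\psi\|_1\le3\cale(\psi),\qquad
\cale(N\psi)\le2\cale(\psi),
\end{equation}
the third inequality following from the first two.

If $\cale(\psi)$ is small, changes in the matching hardly affect the sum of $\psi$
over the holes. Such sums must therefore be kept almost exactly right from the start.
To express this, let
$$\calb(s,g)=\{Az+u:\ -sx\le z\le sx,\ \|u\|_1\le g\}.$$
The support function of this convex set is $s\cale(\psi)+g\|\psi\|_\infty$. So
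$r\in\calb(s,g)$ if and only if $\ip r\psi\le s\cale(\psi)+g$ for all
$\psi\in[-1,1]^V$. The next lemma says that few test functions suffice.

\begin{lemma}
\label{net}
There is a set $\Psi\subseteq[-1,1]^V$ with $\log|\Psi|=O(\alpha nL^2/\eps^2)$, such
that for every $\psi\in[-1,1]^V$ some $\psi_0\in\Psi$ satisfies
$$\|\psi-\psi_0\|_1=O(\cale(\psi)+\alpha n),\qquad
\|N(\psi-\psi_0)\|_1=O(\eps\cale(\psi)+\eps\alpha n).$$
\end{lemma}

\begin{proof}
Let $k=\lceil\alpha n/\eps^2\rceil$. A vector $u$ with $\|u\|_1\le s$ is the mean of a
random vector with values $0$ and $\pm s\one_{\{v\}}$. The average $u'$ of $k$
independent samples satisfies $\EE\|N(u-u')\|_2^2\le\alpha s^2/k$, so for some outcome
$\|N(u-u')\|_1\le\eps s$. There are at most $\binom{2n+k}k=e^{O(kL)}$ possible $u'$.
Hence a set of $\ell_1$-diameter at most $s$ splits into $e^{O(kL)}$ classes, in each of
which $\|N(\psi-\psi')\|_1\le2\eps s$.

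Apply this to $\{\psi\in[-1,1]^V:\cale(\psi)\le b\}$, for each of the $O(L)$ values
$b=2^i\alpha n\le2n$ $(i\ge0)$. By (\ref{energy}), the classes have diameter at most
$6b+4\eps s\le6b+s/2$. Starting from $s=2n$ and splitting $O(L)$ times, we reach
diameter $13b$. Split once more, and put one member of each class in $\Psi$.
\end{proof}

Let $\calw$ be the set of the vectors $w\in[0,3]^E$ given by $w_f=|(N\psi_0)(f)|$,
for $\psi_0\in\Psi$. Write $\bar w_v=\sum_{f\ni v}x_fw_f$, and note that
$\ip\one{\bar w}=3\ip xw$.

We shall give the holes weights, which allows us to set some of them aside.

\begin{definition}
Let $M$ be a matching and let $0\le\omega\le\one-A\one_M$. The triple
$(M,\omega,p)$ is {\em balanced with errors} $g_1,g_2,g_3$, where $g_j\le G_j$, if:
\begin{enumerate}
\item[(B1)] $N(\omega-p\one)\in\calb(\theta p,g_1)$.
\item[(B2)] $\ip\omega{\bar w}\le6p\ip xw+g_1$ for all $w\in\calw$.
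\item[(B3)] $S_\omega\le2pN+F_1+F_2+\Gamma$, for some matrices with $\|F_1\|\le p/4$,
$\|F_2\|_F\le p\sqrt{\alpha n}$, $\Gamma\ge0$ and $\|\Gamma\|_1\le g_2$.
\item[(B4)] $\|\one-A\one_M-\omega\|_1\le g_3$.
\item[(B5)] $|\ip{\one_M-x}w|\le\frac12\ip xw+G_2$ for all $w\in\calw$.
\end{enumerate}
\end{definition}

The imbalance permitted by (B1) can be imitated by weights on the edges of $M$:

\begin{lemma}
\label{correct}
If $M$ satisfies {\rm(B5)} and $-\theta px\le z_0\le\theta px$, then there is a vector
$z$ supported on $M$, with $\|z\|_\infty\le2\theta p$, such that
$NA(z-z_0)\in\calb(O(\eps p),O(G_0))$.
\end{lemma}

\begin{proof}
Given $\psi\in[-1,1]^V$, take $\psi_0$ from Lemma \ref{net}, and the corresponding
$w\in\calw$. By (B5), $\ip xw\le2\ip{\one_M}w+2G_2$. Since $M$ is a matching, it
follows that
$$\ip{Az_0}{N\psi}\le\theta p\,\cale(N\psi)\le
2\theta p\sum_{e\in M}|(N\psi)(e)|+\theta p\bigl(2G_2+3\|N(\psi-\psi_0)\|_1\bigr).$$
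Thus, for a suitable constant $c$, for every $\psi$ there is an admissible $z$ with
$$\ip{NA(z_0-z)}\psi-c\eps p\,\cale(\psi)\le cG_0 .$$
The left side is affine in $z$ and concave in $\psi$. By the minimax theorem one $z$
serves all $\psi$. Since $\calb(s,g)$ is symmetric, the lemma follows.
\end{proof}

The next lemma bounds the effect of a random change on (B1)--(B5). Products of
vectors, such as $\kappa\bar w$, are taken entry by entry.

\begin{lemma}
\label{noise}
Let $Z\in\R^E$ be $B$-controlled with centre $\Delta$ and activity $a$, let $Z'$ be
a random vector with $\EE\|Z'\|_1\le B\alpha n$, and fix $\kappa\in[0,1]^V$. Suppose
that
\begin{equation}
\label{activity}
\begin{gathered}
\|(NAa-p\one)_+\|_1+\ip{Aa}{\one-\kappa}=O(G_3),\\
\ip aw+\ip{Aa}{\bar w}=O(p\ip xw+G_3)\quad(w\in\calw).
\end{gathered}
\end{equation}
Put $\xi=\kappa\,A(Z-\Delta)$ and $V'=\{v:(NAa)_v\le p\}$. Then for some outcome:
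\begin{enumerate}
\item[(a)] $\|Z'\|_1+|\ip{A(Z-\Delta)}{\one-\kappa}|=O(G_0)$.
\item[(b)] $|\ip{Z-\Delta}w|+|\ip\xi{\bar w}|=O(\eps p\ip xw+G_0)$ for all $w\in\calw$.
\item[(c)] $N\xi\in\calb(O(\eps p),O(G_0))$.
\item[(d)] The restriction of $S_\xi$ to $V'\times V'$ is a sum $F_1+F_2$, where
$\|F_1\|\le\eps p$ and $\|F_2\|_F\le\eps p\sqrt{\alpha n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use four events, each of probability at least $0.9$ when $c_3$ is large. The first
is $\|Z'\|_1\le G_0$. The second is that the deviation in (\ref{tail}), with $h=G_0$,
occurs for none of the $O(|\Psi|)$ vectors
$$A^{\top}(\one-\kappa),\qquad w,\qquad A^{\top}(\kappa\bar w),\qquad
A^{\top}(\kappa N\psi_0)\qquad(w\in\calw,\ \psi_0\in\Psi).$$
Since $\eps G_3\le G_0$, these two events give (a) and (b). If $w$ corresponds to
$\psi_0$, the entries of the last vector are bounded in absolute value by those of
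$w+A^\top(\one-\kappa)$. So, by (\ref{energy}), we also get
\begin{equation}
\label{onnet}
|\ip{N\xi}{\psi_0}|=O(\eps p\,\cale(\psi_0)+G_0)\qquad(\psi_0\in\Psi).
\end{equation}

Each $(N\xi)_v$ is a linear form in $Z-\Delta$ with coefficients in $[0,3\alpha/2]$.
Dividing it by $\alpha$ and integrating (\ref{tail}), we get
$\EE\bigl(|(N\xi)_v|-\eps(NAa)_v\bigr)_+\le18B\alpha/\eps$. The third event is that
these excesses add up to at most $G_0$. Then
$\sum_v(|(N\xi)_v|-\eps p)_+=O(G_0)$, and hence
$$|\ip{N\xi}{\psi-\psi_0}|\le\eps p\|\psi-\psi_0\|_1+O(G_0)
\qquad(\psi,\psi_0\in[-1,1]^V).$$
With (\ref{onnet}) and Lemma \ref{net}, this gives (c).

Let $S$ be the restriction in (d), let $\gamma=(B\alpha p)^{-1/2}$, and let $X_f$ be
$\gamma$ times the restriction of $S_{\kappa\one_f}$. The row sums of $X_f$ are at most
$3\alpha\gamma/2\le1/B$. Those of the non-negative matrix $\sum a_fX_f^2$ are at most
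$3\alpha\gamma^2p/2$, by the definition of $V'$. Hence
$\EE\tr(e^{\gamma S}+e^{-\gamma S})\le2e^{3/2}n\le9n$. The fourth event is that this
trace is at most $90n$. By (\ref{range}), $\gamma\eps p\ge2L$. An eigenvalue $\lambda$
with $|\lambda|>\eps p$ satisfies $\lambda^2\le(\eps p)^2e^{\gamma(|\lambda|-\eps p)}$,
so the squares of these eigenvalues add up to at most
$90n(\eps p)^2e^{-2L}\le(\eps p)^2\alpha n$. This gives (d).
\end{proof}

\section{Alternating walks}

Let $(M,\omega,p)$ be balanced. A {\em link system} assigns to each edge $uvc$ and
each choice of a vertex $c$ in it a number $y(c,uv)\in[0,x_{uvc}\omega_c]$, in such a
way that
$$\deg(u):=\tfrac12\sum_{c,v}y(c,uv)\le(1+\theta)p\qquad(u\in V).$$
Let $\hat y_f$ be the sum of the three numbers assigned to $f$. Note that $\hat y$
vanishes on $M$. Put
\begin{equation}
\label{rates}
q=(1+2\theta)p,\qquad r=\frac{\delta q}{0.9L},\qquad\mu=3\delta q-0.1r .
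\end{equation}
If links are added with probabilities $\delta\hat y$ along alternating cycles, the
edges of $M$ have to be removed with probability about $3\delta p$. The point of the
next lemma is that the slightly smaller $\mu$ suffices.

\begin{lemma}
\label{move}
Let $y$ be a link system, and let $z$ be supported on $M$, with
$\|z\|_\infty\le2\theta p$. Then there are a set $M^-\subseteq M$ with
$r|M^-|=O(G_2)$, and a random matching $M'$, such that $\one_{M'}=\one_M+Z+Z'$, where
$\EE\|Z'\|_1\le B\alpha n$ and $Z$ is $B$-controlled with centre and activity
$$\Delta=\delta\hat y-\mu\one_M-2\delta z-1.2r\one_{M^-},\qquad
a=\delta\hat y+4\delta p\one_M .$$
\end{lemma}

\begin{proof}
{\em The walk.}
Partition the holes arbitrarily into triples. These triples and the edges of $M$ are
called {\em blocks}. Let $P(u,v)=1/2$ if $u,v$ are distinct vertices of one block, and
$P(u,v)=0$ otherwise.

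A {\em real step} from $u$ to $v$ with {\em label} $c$ has probability $y(c,uv)/(2q)$,
and its {\em edge} is $uvc$. Labels are always holes. Put
$d_u=1-\deg(u)/q\ge\theta/2$. A {\em dummy step} from $u$ to $v$ has probability
$W_0(u,v)=d_ud_v/\|d\|_1\le\alpha$, and it has no label and no edge. The transition
matrix $W$ of a step is symmetric and doubly stochastic, and $W\le S_\omega/q+W_0$.
From any vertex, a step has a prescribed end, or a prescribed label, with probability
at most $2\alpha/p$.

A {\em half-walk} consists of $L$ steps, the $i$-th from $u_{i-1}$ to $v_i$, where
$P(v_i,u_i)=1/2$ for $1\le i<L$. It {\em starts} at $u_0$, {\em ends} at $v_L$, and
{\em visits} the blocks of $v_1,\ldots,v_L$. Its probability is $2^{1-L}$ times the
product of the probabilities of its steps. The transition matrix from start to end is
$Q_L$, where $Q_1=W$ and $Q_{i+1}=WPQ_i$.

\medskip
{\em The walk spreads out.}
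We define matrices $0\le R_i\le Q_i$, beginning with $R_1=W$. With the matrices from
(B3), let
$$R_{i+1}=\min\Bigl(Q_{i+1},\ \bigl[(2N+W_0+F_1/q+F_2/q)PR_i\bigr]_+\Bigr).$$
Then $Q_{i+1}-R_{i+1}\le\Gamma PR_i/q+WP(Q_i-R_i)$. The row and column sums of $PR_i$
are at most $1$, so $\|Q_L-R_L\|_1\le LG_2/p$. The entries of $(2N+W_0)PR_i$ are at most
$2\alpha$, and their sum is at most $3n$. Therefore
$\|R_{i+1}\|_F\le\|R_i\|_F/4+4\sqrt{\alpha n}$. As $\|R_1\|_F\le\sqrt n$, we get
$\|R_L\|_F\le7\sqrt{\alpha n}$.

Let $R$ be $R_L$ with its entries truncated at $\delta r$. Then
\begin{equation}
\label{spread}
\|R\|_F^2\le49\alpha n,\qquad\|Q_L-R\|_1\le LG_2/p+49\alpha n/(\delta r).
\end{equation}
A block is {\em good} if $\sum_uR(u,v)\ge0.99$ for each of its vertices $v$. Let $M^-$
consist of the edges of $M$ that are not good. By (\ref{spread}), $r|M^-|=O(G_2)$.

\medskip
{\em Weights.}
Declare each edge of $M$ {\em open} with probability $r$, independently. Let $M^\circ$
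be the set of open edges, and call their vertices open too. For $e\in M$ let $\chi_e$
be the indicator that $e$ is open, and for the other blocks put $\chi_e=r$. A half-walk
starting in the block $e$ gets as its weight $0.9\chi_e$ times its probability. For each
$e\in M$ add a {\em trivial walk}, with no steps and one visit to $e$, of weight
$(0.1+\delta)r+2\delta z_e\ge0$.

Let $\vis(e)$ be the total weight of the visits to a block $e$, and $\st(f)$ that of
the real steps with edge $f$. Since $W$ and $P$ are doubly stochastic,
$\EE\st(f)=0.9rL\hat y_f/q=\delta\hat y_f$, and the half-walks contribute
$2.7rL=3\delta q$ to $\EE\vis(e)$. Let $s_e=1.2r$ if $e$ is good, and $s_e=0$
otherwise. Define random vectors $\Delta^\circ$ and $a^\circ$ by
$\Delta^\circ_f=a^\circ_f=\st(f)$ for $f\notin M$, and
$$\Delta^\circ_e=-(1-\delta)\chi_e-\vis(e)+s_e,\qquad a^\circ_e=\chi_e+\vis(e)
\qquad(e\in M).$$
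Then $\EE\Delta^\circ=\Delta$ and $\EE a^\circ\le a$. Both vectors are affine functions
of the $\chi_e$ $(e\in M)$. The coefficient $a^e$ of $\chi_e$ in $a^\circ$ has
$\|a^e\|_1\le6L$, and its coefficient $\Delta^e$ in $\Delta^\circ$ satisfies
$-a^e\le\Delta^e\le a^e$.

\medskip
{\em Gluing.}
Mark the fraction $R(u,v)/Q_L(u,v)$ of the weight of each half-walk from $u$ to $v$,
and let $\sigma_v$ be the marked weight ending at $v$. If $v$ is in a good block then
$\EE\sigma_v\ge0.89r$, and each $\chi_e$ has coefficient at most $3\delta r$ in
$\sigma_v$. By Chernoff's inequality, $\Pr(\sigma_v<0.8r)\le\alpha$.

In each good block whose three vertices have $\sigma_v\ge0.8r$ do the following. For
each of its three pairs $\{v,v'\}$, and any two half-walks ending at $v$ and $v'$, with
marked weights $\ell$ and $\ell'$, transfer the weight
$0.4r\ell\ell'/(\sigma_v\sigma_{v'})$ from both of them to a {\em glued walk}. This walk
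is their union, with the two last visits counted as one. No half-walk loses more than
its marked weight. The weights of steps are unchanged, and the weight of the visits to
the block drops by $1.2r$. (We keep the notation $\vis$ for the weight before gluing.)

\medskip
{\em Discarding.}
A block $e$ is {\em overloaded} if $\vis(e)>\delta$. A label is {\em overloaded} if the
steps carrying it have weight more than $2\delta$. In both cases the mean is at most
half the threshold, and each $\chi_e$ has coefficient $O(L\alpha/p)$. Discard the walks
that start in or visit an overloaded block, or carry an overloaded label. By Chernoff's
inequality and (\ref{range}), their expected weight is at most $\alpha n$. The same bound
holds for the sum of $1+\vis(e)$ over the overloaded blocks.

A walk is {\em simple} if the blocks it starts in, the blocks it visits and the blocks
of its labels are all distinct. Discard the walks that are not simple. To estimate
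their weight, run at most $2L$ steps, alternating with $P$, from a uniformly random
vertex. The end or the label of a step falls in a given earlier block with probability
$O(\alpha/p)$. The end and the label of the same step fall in one block with probability
at most $\alpha/q$, since the step begins at a uniform vertex and $x$ is diffuse. So some
block is repeated with probability $O(L^2\alpha/p)$.

A glued walk whose halves start in different blocks has expected weight at most $r$
times the product of the probabilities of its halves, and steps are reversible. Hence
the non-simple walks of this kind, together with the non-simple half-walks, have expected
weight $O(rnL^2\alpha/p)=O(\alpha n)$. The glued walks whose halves start in the same
block have expected weight $O(\|R\|_F^2)=O(\alpha n)$.

\medskip
{\em Pieces.}
Cut each remaining walk at its visits to open edges, deleting these visits. Each
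resulting {\em piece} inherits the weight of the walk. Its {\em effect} is to add the
edges of its real steps, and to remove the edges of $M$ that it visits. Its {\em support}
is the union of the added edges and the visited blocks. Pieces with empty support are
ignored. For each open edge $e$ that is not overloaded, make one further piece, of weight
$\delta-\vis(e)+s_e\in[0,2\delta]$, whose support is $e$ and whose effect is to add $e$.

Let $\lambda$ be the vector of weights of the pieces, and $\Phi$ the matrix whose columns
are their effects. The columns have $\ell_1$-norm at most $4L$. If $J$ is a set of pieces
with disjoint supports, then
\begin{equation}
\label{newmatching}
\one_{M'}=\one_M-\one_{M^\circ}+\Phi\one_J
\end{equation}
defines a matching. Indeed, the added edges are disjoint, and each of their vertices is a
hole, or is open, or lies in an edge removed by the same piece.

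If nothing is overloaded or discarded, and all good blocks are glued, then
$\Phi\lambda-\one_{M^\circ}=\Delta^\circ$. (At an open edge this is ensured by the
further piece.) In general, the estimates above give
\begin{equation}
\label{defect}
\EE\|\Phi\lambda-\one_{M^\circ}-\Delta^\circ\|_1=O(L\alpha n).
\end{equation}

We check the hypotheses of Lemma \ref{round} for the supports. They have size at most
$12L$. A vertex $v$ that is not open has $\lambda(v)\le4\delta$, and an open one has
$\lambda(v)\le0.9+3\delta$. A support contains at most three open vertices, so the sum
of $\lambda(v)$ over it is at most $3$. Let $u\ne u'$ be open. The uncut glued walks
starting at $u$ and $u'$ have weight at most
$$r^{-1}\sum_{P(v,v')>0}R(u,v)R(u',v')\le2\delta .$$
Any other piece containing both vertices is a further piece, or was cut off at a visit
to the block of $u$ or of $u'$. So $\lambda$ is $6\delta$-diffuse.

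Given $M^\circ$, apply Lemma \ref{round} with $s=12L$, $\eta=1/20$ and $\beta=6\delta$.
We have $|\lambda|\le n$, so $\EE\|F\|_1\le\alpha n$ if $c_1$ is large. Define $M'$ by
(\ref{newmatching}), and put
$$Z=\Delta^\circ+\Phi(\one_J+F-\lambda),\qquad Z'=\one_{M'}-\one_M-Z.$$
By (\ref{defect}), $\EE\|Z'\|_1=O(L\alpha n)$, which is at most $B\alpha n$.

\medskip
{\em Control.}
The absolute values of the effects, weighted by $\lambda$, add up to at most $a^\circ$.
So, by (\ref{square}), given $M^\circ$ the vector $Z$ is $B_1$-controlled with centre
$\Delta^\circ$ and activity $a^\circ$, where $B_1=4LB_0$. Take $c_2$ so large that
$B\ge B_1+24L$, and let $\|X_f\|\le1/B$. Put
$D_e=\sum_f(\Delta^e_fX_f+B_1a^e_fX_f^2)$. Then $\|D_e\|\le1$, and by (\ref{square}),
$D_e^2\preceq24L\sum_fa^e_fX_f^2$. Conditioning on $M^\circ$, and then applying
(\ref{lieb}) to each $\chi_e$, we get
\begin{align*}
\EE\tr\exp\Bigl(Y+\sum(Z_f-\Delta_f)X_f\Bigr)
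&\le\EE\tr\exp\Bigl(Y+B_1\sum a_fX_f^2+\sum_{e\in M}(\chi_e-r)D_e\Bigr)\\
&\le\tr\exp\Bigl(Y+(B_1+24L)\sum a_fX_f^2\Bigr).
\end{align*}
Thus $Z$ is $B$-controlled.
\end{proof}

\section{An almost perfect matching}
\label{sec:proof}

We now apply Lemma \ref{move} repeatedly. The additive errors must not be multiplied
from one round to the next. This is the purpose of the weights $\omega$: a surplus of
holes loses its weight, and is charged to (B4) alone.

\begin{proof}[Proof of Theorem \ref{perfect}]
We construct balanced triples in at most $T+1$ rounds. Each round will increase $g_j$ by
$O(G_{j-1})$. Since $G_j=L(T+1)G_{j-1}$, the conditions $g_j\le G_j$ are then preserved.

\medskip
{\em The first round.}
Let $p=L^{-2}$. Apply Lemma \ref{round} to $\Delta=(1-p)x$, with $s=3$, $\eta=p$ and
$\beta=\alpha$, and put $M=J$, $Z=\one_J+F$, $Z'=-F$. If $c_2$ is large, $Z$ is
$B$-controlled with activity $a=px$. Choose the outcome by Lemma \ref{noise}, with
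$\kappa=\one$; here $V'=V$. Let
$$\omega=\one-A\one_M=p\one-\xi-AZ'.$$
Then (B1)--(B4) hold with errors $O(G_0)$, and
$|\ip{\one_M-x}w|\le2L^{-2}\ip xw+O(G_0)$ for all $w\in\calw$.

\medskip
{\em A later round.}
Let $(M,\omega,p)$ be balanced, with $p$ as in (\ref{range}). By (B1) there is a vector
$d=p\one+Az_0$, where $-\theta px\le z_0\le\theta px$, such that
$\|N\omega-d\|_1\le G_1$. Let $h_u=d_u/\max(d_u,(N\omega)_u)$, and define
$$y(c,uv)=x_{uvc}\,\omega_ch_uh_v,\qquad\ell_c=\sum_{uv}y(c,uv).$$
This is a link system, and
\begin{equation}
\label{trim}
A\hat y=\ell+2\deg,\quad\ell\le\omega,\quad\deg\le d,\quad
\|\omega-\ell\|_1+\|d-\deg\|_1=O(G_1).
\end{equation}
Take $z$ from Lemma \ref{correct}, and apply Lemma \ref{move}. Put $\rho=1-\delta-\mu$ and
$p'=\rho p+\mu-2\delta p$. By (\ref{rates}),
\begin{equation}
\label{progress}
p'-\rho p\ge0.9\delta p,\qquad p'\le\Bigl(1-\frac\delta{10L}\Bigr)p .
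\end{equation}

The vector $m=\one-A(\one_M+\Delta)$ is the predicted indicator of the new holes. Our
target for the new weights is
\begin{equation}
\label{target}
t=\rho\omega+\mu\one+2\delta(Az-d)=\rho\omega+(p'-\rho p)\one+2\delta A(z-z_0).
\end{equation}
By (\ref{progress}),
\begin{equation}
\label{tbounds}
\tfrac12\delta p\one\le t\le\rho\omega+\tfrac32(p'-\rho p)\one .
\end{equation}
For a vertex $v$ covered by $M$, and for a hole $v$, respectively, we have
\begin{align*}
m_v-t_v&=2\delta(d_v-\deg(v))+1.2r(A\one_{M^-})_v,\\
m_v-t_v&=2\delta(d_v-\deg(v))+\delta(\omega_v-\ell_v)+(1-\mu)(1-\omega_v).
\end{align*}
So $t\le m$ and $\|m-t\|_1\le g_3+O(G_2)$. Let $\kappa_v=t_v/m_v$.

We verify (\ref{activity}). By (\ref{trim}), $Aa\le\delta\omega+7\delta p\one$. Since
$m_v\ge1/2$ at holes and $m_v\ge\delta p/2$ elsewhere, $Aa\le14m$, and hence
$\ip{Aa}{\one-\kappa}\le14\|m-t\|_1=O(G_3)$. The bound on $Aa$ and (B1) give
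$\|(NAa-p\one)_+\|_1\le G_1$, and also $p|V\setminus V'|\le G_1$. The same bound and (B2)
give the required estimate for $\ip{Aa}{\bar w}$. Finally, by (B2) and (B5),
\begin{equation}
\label{drift}
\ip aw\le\delta\ip\omega{\bar w}+4\delta p\ip{\one_M}w
=O\bigl(\delta p(\ip xw+G_2)+G_1\bigr).
\end{equation}
Choose the outcome by Lemma \ref{noise}, and put
\begin{equation}
\label{newweights}
\omega'=\kappa\,(\one-A\one_{M'})=t-\xi-\kappa\,AZ'.
\end{equation}

We show that $(M',\omega',p')$ is balanced. Note that every term $O(\eps p)$ is smaller
than $\theta(p'-\rho p)$, by (\ref{progress}) and the choice of $\eps$.

(B1) By (\ref{target}) and (\ref{newweights}),
$$\omega'-p'\one=\rho(\omega-p\one)+2\delta A(z-z_0)-\xi-\kappa\,AZ'.$$
By Lemma \ref{correct} and parts (a), (c) of Lemma \ref{noise}, $N$ maps this vector into
$\calb(\rho\theta p+O(\eps p),\,g_1+O(G_0))$.

(B2) By (\ref{tbounds}) and parts (a), (b),
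$$\ip{\omega'}{\bar w}\le
\bigl(6\rho p+\tfrac92(p'-\rho p)+O(\eps p)\bigr)\ip xw+g_1+O(G_0).$$

(B3) By (\ref{tbounds}), $0\le S_t\le2p'N+\rho(F_1+F_2+\Gamma)$. On $V'\times V'$ we have
$S_{\omega'}=S_t-S_\xi-S_{\kappa AZ'}$. Subtract the two matrices of part (d) from
$\rho F_1$ and $\rho F_2$. To $\rho\Gamma$ add the absolute values of the entries of
$S_{\kappa AZ'}$, and the entries of $S_{\omega'}$ outside $V'\times V'$. The former have
sum $O(G_0)$. The latter have sum at most $2\sum_{v\notin V'}(N\omega')_v=O(G_1)$, by (B1)
for $\omega'$.

(B4) By part (a),
$$\|\one-A\one_{M'}-\omega'\|_1=\ip{\one-\kappa}{m-A(Z-\Delta)-AZ'}
=\|m-t\|_1+O(G_0).$$

(B5) Since $-a\le\Delta\le a$, part (b) shows that in this round $\ip{\one_M}w$ changes by
at most a constant times the right side of (\ref{drift}). By (\ref{progress}), the sum of
$\delta p$ over all the rounds is at most $10/L$. Adding up the changes since the first
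round, we get $|\ip{\one_{M'}-x}w|=O((\ip xw+G_2)/L)$.

\medskip
{\em The end of the process.}
By (\ref{progress}), after at most $T$ later rounds we reach a balanced triple with
$p<\alpha L^{c_3}$. Since $N$ is doubly stochastic, (B1) gives
$\|\omega\|_1\le2pn+G_1$. By (B4), the number of holes is at most
$2pn+G_1+G_3\le\alpha nL^{O(1)}$.
\end{proof}

\section{The special cases of tripartite hypergraphs and families of matchings}

The {\em codegree} of a pair of vertices is the number of edges containing it. In a
$D$-regular tripartite $3$-graph the weighting $x\equiv1/D$ is a perfect fractional
matching, and each side is a cover of size $|x|$. Theorem \ref{main} then takes the form
of K\"onig's theorem:

\begin{corollary}
If $H$ is a $D$-regular tripartite $3$-graph with codegrees at most $m\le D$, then
$$\nu(H)\ge\Bigl(1-C\frac mD\log^C\frac{3D}m\Bigr)\tau(H).$$
\end{corollary}

A {\em rainbow matching} for a family of matchings in a graph is a set of disjoint edges
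chosen from distinct members of the family. Aharoni and Berger \cite{ab} conjectured that
$n$ matchings of size $n$ in a bipartite graph have a rainbow matching of size $n-1$. The
argument of \cite{woolbright} gives $n-\sqrt n$. If no edge is used many times, we get
within a power of $\log n$ of the conjecture, and the graph need not be bipartite.

\begin{corollary}
Let $M_1,\ldots,M_n$ be matchings of size $n$ in a simple graph, with no edge in more than
$m\le n$ of them. Then they have a rainbow matching of size at least
$n-Cm\log^C(3n/m)$.
\end{corollary}

\begin{proof}
Give weight $1/n$ to each triple $\{i,u,v\}$ with $uv\in M_i$. This is an $(m/n)$-diffuse
fractional matching of total weight $n$, and Theorem \ref{main} applies.
\end{proof}

We made no attempt to optimise $C$. For Latin squares and Steiner triple systems the bounds
of \cite{kpsy} and \cite{montgomery} are sharper than Corollary \ref{linear}, and we do not
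know whether the logarithmic factor can be removed in general. The best exponent for linear
$k$-graphs with $k\ge4$ is not determined here.

\end{document}
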